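\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\step}[1]{\medskip\noindent{\it\underline{#1}}\ }

\begin{document}
\title{Type I singularities of the pressure for smooth\\ solutions of the Euler equations in $\mathbb R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a solution of the unforced incompressible Euler equations in $\R^3$, with initial velocity in every Sobolev space, which blows up at a time $T$ and satisfies
$$\|D^2p(t)\|_{L^\infty}\le \frac{M}{(T-t)^2},\qquad 0\le t<T.$$
Hence the smallness assumption in the Type I criterion of Chae and Constantin cannot be removed, even for $C^\infty$ data. The same construction gives a smooth solution which blows up although $\int_0^T\|D^2p\|_{L^\infty}^{1/2}dt<\infty$. Thus the scale invariant analogue of the Beale--Kato--Majda criterion for the pressure is false.

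\noindent{\bf keywords:} Euler equations, type I singularity, Hessian of the pressure
\end{abstract}

\section{Introduction}
We study the motion of an ideal fluid filling $\R^3$,
$$
(E)\left\{\begin{aligned}&u_t+u\cdot\nabla u=-\nabla p,\\ &\nabla\cdot u=0,\quad u(x,0)=u_0(x),\end{aligned}\right.
$$
with velocity $u$, pressure $p$ and vorticity $\omega=\nabla\times u$. Data in $W^{2,q}$, $q>3$, have a unique local solution \cite{kp}, which continues as long as $\|\omega\|_{L^\infty}$ is integrable in time \cite{bkm}. Using the identity $D_t^2\omega=-(D^2p)\omega$, Chae and Constantin \cite{cc} (see also \cite{cc2}) excluded blow up at $T$ under the condition
\begin{equation}\label{small}
\limsup_{t\to T}\,(T-t)^2\|D^2p(t)\|_{L^\infty}<1 .
\end{equation}
The left side is scale invariant. This raises the question whether its finiteness already excludes blow up, or whether smooth data can produce a Type I singularity of the pressure.

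Singularities with the self-similar rate are known for $C^{1,\alpha}$ data \cite{elg,cmz,shk,chen,swzz}, and for smooth data at a boundary \cite{ch}. Blow up from smooth data without a boundary was obtained recently by OpenAI \cite{oai} (see the exposition \cite{zheng}), by Alp\"oge, Buckmaster and Coiculescu \cite{abc}, and by Shao, Wei and Zhang \cite{swz}. These theorems contain no Type I bound. Our first result answers the question above. We write $H^\infty=\bigcap_rH^r(\R^3)$.

\begin{thm}\label{t1}
There is $M<\infty$ with the following property. For every $T>0$ there is a divergence free $u_0\in H^\infty$ whose solution of (E) belongs to $C([0,T);H^r)$ for all $r$ and satisfies:
\begin{itemize}
\item[(i)] $u$ is bounded on $\R^3\times[0,T)$, and $|\omega(0,t)|\to\infty$ as $t\nearrow T$;
\item[(ii)] $\|D^2p(t)\|_{L^\infty}\le M(T-t)^{-2}$ for $0\le t<T$.
\end{itemize}
\end{thm}

\noindent{\bf Remark 1.1 } Since $u$ is bounded, smallness is also necessary in the local criterion \cite[Theorem 1.2(ii)]{cc}. Our constant $M$ is very large. Our solution has $\limsup_{t\to T}(T-t)|\omega(0,t)|=\infty$, so the Type I condition for the pressure does not imply the one for $\nabla u$. We do not decide whether smooth data in $\R^3$ can blow up with $\|\nabla u\|_{L^\infty}\le C/(T-t)$.

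\medskip
\noindent{\bf Remark 1.2 } In a cascade from smooth data, a wave of high frequency must be amplified by more than any power of that frequency. In \cite{oai,abc} the rate of amplification is of order $|D^2p|^{1/2}$, and under (ii) such a rate gives only a power of $(T-t)^{-1}$. We use instead an instability which costs almost no pressure.

\medskip
The integral condition on $D^2p$ with the scaling of the Beale--Kato--Majda criterion is $\int_0^T\|D^2p\|_{L^\infty}^{1/2}dt<\infty$. It does not exclude blow up either.

\begin{thm}\label{t2}
For every $T>0$ there is a solution as in Theorem \ref{t1}, with (ii) replaced by
$$\int_0^T\|D^2p(t)\|_{L^\infty}^{\theta_0}\,dt<\infty,\qquad \theta_0=\tfrac12+10^{-5}.$$
\end{thm}

\noindent{\bf Remark 1.3 } The method of successive layers is due to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{cm,cmz}. The waves are those of Kelvin, Orr \cite{orr} and Craik--Criminale \cite{cr}, localized as in \cite{fv,lh}. From \cite{oai,abc} we take the separate treatment of mean and oscillatory corrections (see also \cite{chev}), the use of a one-sided wave profile, and the two-point problem in time, which is coercive under an upper bound on $D^2p$ (compare \cite{br}). A nonlinear Lagrangian correction also appears in \cite{swz}. Section 2.3 proves the version of these tools that we need. Rotation is used as a control, by means of a force, in \cite{ab}. The new ingredients are the amplifier of Section 2.2 and the unforced control of the velocity gradient in Sections 2.4 and 2.5.

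\section{The Proof of the Main Theorems}
By scaling we take $T=1$. We write $\tau=1-t$, $(\nabla u)_{ij}=\partial_ju_i$, $(v\otimes k)x=(k\cdot x)v$ and $\hat k=k/|k|$. Fix $\delta=10^{-3}$, a large integer $b$, and $D=4b^2$. Let $N_j=N_0^{b^{2j}}$. For $N=N_j$ put
$$K=N^b,\qquad N_+=K^b=N_{j+1},\qquad h=N^{-(1-\delta)/b},\qquad h_+=K^{-1+\delta}.$$
An exponent $C$ on $N$, $K$ or $\Gamma$ is always an absolute constant. Finitely many of these occur, and we choose $b$ so that $N^C\le K^{1/1000}$ and $K^C\le N_+^{1/1000}$ for all of them. Other constants, including exponents on $\Lambda$ and $\lambda$, may depend on $b$ but not on $N$. The number $N_0$ is chosen last.

At stage $N$ the velocity gradient at the origin is a shear of strength $N$ whose direction turns very slightly. Turning it back and forth within the shear layers amplifies a short wave by $\exp(N^c)$ and produces almost no pressure. Turning it across the layers produces a prescribed pressure, under which the wave grows into the next shear, of strength $N_+$. The turning needed at the next stage is generated by many small waves on an intermediate shear of strength about $K$.

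\subsection{Linear flows and plane waves}
A {\it history} is a smooth trace free matrix $A(t)$, $0\le t\le1$, such that $P[A]=-A'-A^2$ is symmetric. Equivalently, the vector $\omega=\omega[A]$ defined by $(A-A^T)x=\omega\times x$ solves $\omega'=A\omega$. Then $\omega''=-P[A]\omega$. If $u$ is an odd solution of (E), then $\nabla u(0,t)$ is a history with $P=D^2p(0,t)$. Let $F=F[A]$ solve $F'=AF$, $F(0)=I$. For $\Gamma\ge2$, we call $A$ {\it $\Gamma$-bounded} if $|A|,|F|,|F^{-1}|\le\Gamma$.

A {\it ray} is a nonzero solution of $k'=-A^Tk$. Along a ray, $k\cdot\omega$ is constant. A {\it wave} on $k$ is a matrix $H=v\otimes k$ with $v\perp k$ and $v'+Av\parallel k$; that is,
$$v'+Av=2(\hat k\cdot Av)\hat k .$$
We use the same words when $A$ is only piecewise continuous. If $A$ is a history and $s\in\R$, then $A+sH$ is a history, $H$ is one of its waves, and
\begin{equation}\label{add}
\begin{aligned}
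P[A+sH]&=P[A]+s\Pi[H],\qquad \Pi[H]=-2\tr(AH)\,\hat k\otimes\hat k,\\
F[A+sH]&=(I+s\,\eta\otimes k)F,\qquad \eta=F\textstyle\int_0^tF^{-1}v\ \perp k .
\end{aligned}
\end{equation}
Let $H\neq0$, let $n=\hat v\times\hat k$, and let $a_{ij}$ be the entries of $A$ in the frame $(\hat v,\hat k,n)$. Then
\begin{equation}\label{frame}
\begin{gathered}
\hat v'=a_{21}\hat k-a_{31}n,\qquad \hat k'=-a_{21}\hat v-a_{23}n,\qquad n'=a_{31}\hat v+a_{23}\hat k,\\
(\log|v|)'=-a_{11},\qquad(\log|k|)'=-a_{22},\qquad(\log|H|)'=a_{33}.
\end{gathered}
\end{equation}
Let $\lambda_2[A]$ denote the middle eigenvalue of the symmetric part of $A(0)$.

\begin{lem}\label{convex}
Let $A$ be a history with $P[A]\le1/(4\tau^2)$ and $\lambda_2[A]\ge-1/2$. Every ray carries a wave $H\ne0$ for which $z=\tau^{-1/2}|H|$ satisfies
$$z'\ge0,\qquad z''\ge|n'|^2z.$$
If $|A|\le\Gamma$, then $|H(t')|\le3\Gamma^{1/2}|H(t)|$ for $t'\le t$.
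\end{lem}
\pf The vector $\zeta=\omega[H]=k\times v$ equals $-|H|n$. Differentiating $\omega''=-P\omega$ for $A+sH$ at $s=0$ gives $\zeta''+P\zeta\parallel k$. Hence $|H|''=(|n'|^2-n\cdot Pn)|H|$, and $y=z'/z=a_{33}+1/(2\tau)$ satisfies
$$y'\ge|n'|^2-y^2+y/\tau .$$
By the min-max principle we can choose $n(0)\perp k(0)$ with $a_{33}(0)\ge-1/2$. Then $y\ge0$ for all $t<1$, and the first assertions follow. For the last one, use $z'\geq0$ when $\tau\ge1/\Gamma$ and $|a_{33}|\le\Gamma$ afterwards. $\square$

\medskip
A {\it weight} is a continuous nondecreasing function $g$ with $0<g\le1$. Given $g$ and $\Gamma$, a ray is {\it amplified} if it carries a wave $H_0\ne0$ with
\begin{equation}\label{amp}
|H_0(t')|/g(t')\le\Gamma\,|H_0(t)|/g(t)\qquad(t'\le t).
\end{equation}

\begin{lem}\label{green}
Let $k$ be an amplified ray of a $\Gamma$-bounded history $A$.
\begin{itemize}
\item[(i)] There is a real linear operator $f\mapsto v$ such that $v\perp k$, $v'+Av-f\parallel k$, and
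$\sup(|v|+|v'|)/g\le\Gamma^C\sup|f|/g$.
\item[(ii)] Let $|\bar A-A|\le\e\le\Gamma^{-C}$. Let $\bar H$ be a wave of $\bar A$ with $|\bar H|\le g$, whose ray agrees with $k$ at some time. Then $k$ carries a wave $H$ with $|H-\bar H|\le\Gamma^C\e g$.
\end{itemize}
\end{lem}
\pf Write $v=x\hat v_0+yn$ in the frame of $H_0$. By \eqref{frame} the equation becomes
\begin{equation}\label{tri}
(|H_0|y)'=|H_0|\,f\cdot n,\qquad \Big(\frac{x}{|v_0|}\Big)'=\frac{f\cdot\hat v_0-(a_{13}+a_{31})y}{|v_0|}.
\end{equation}
Solve it with $y(0)=0$ and $x(1)=0$. Since $g$ is nondecreasing and $|k|$ varies by a factor at most $\Gamma^2$, \eqref{amp} gives (i). In (ii) normalize $|k(0)|=1$. By Duhamel's formula the two rays, and their derivatives, differ by at most $\Gamma^C\e$. The projection of $\bar v$ on $k^\perp$ therefore solves the equation in (i) with $|f|\le\Gamma^C\e g$. Subtract the solution given by (i). $\square$

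\subsection{The model flow}
A {\it growth law} for $N$ is a smooth nondecreasing function $Y>0$ on $[0,1]$ such that, with $q=Y''/Y$,
\begin{equation}\label{law}
\begin{gathered}
Y={\rm const}\le N^{-D}\ \text{ for }\tau\ge h/3,\qquad Y=1\ \text{ for }\tau\le h^{1+\delta},\\
q\ge-\frac1{10\tau^2},\qquad |q^{(r)}|\le C_rN^{(r+2)/b}\quad(r\ge0).
\end{gathered}
\end{equation}
We fix a growth law for each $N_j$, $j\ge1$, put $Q=\sum_j|q_j|$, and assume that
\begin{equation}\label{Q}
\text{the solution of }\ y''=(Q+1)y,\ \ y(0)=y'(0)=1,\ \text{ obeys }\ y\le C\tau^{-C}.
\end{equation}
The two theorems correspond to two choices of growth laws, made in Section 2.6.

Fix a smooth 1-periodic function $\psi_0\not\equiv0$, vanishing near the integers, with $|\psi_0|\le1$. Let $J=\{h/2\le\tau\le h\}$ and $\Omega=2\lfloor h^{-\delta/2}\rfloor/h\le N^{1/b}$. Put $\psi=\psi_0(\Omega(h-\tau))$ on $J$ and $\psi=0$ elsewhere. Define
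$$\beta=\psi',\qquad U=Ne_1+\beta e_3,\qquad\gamma=\frac1{2N}(0,q,-\beta').$$
Let $O(t)\in SO(3)$ be any solution of $O'=O(\gamma\otimes e_1-e_1\otimes\gamma)$. The {\it model flow} is
$$\mathcal A_N=O\,[\,U\otimes e_2+\gamma\otimes e_1+e_1\otimes\gamma\,]\,O^T .$$
Note that $|\gamma|\le N^{-1/2}$ and $\tr\mathcal A_N^2=q+2|\gamma|^2$.

We use components in the moving frame $O$. The equation $\xi'=\mathcal A_N\xi$ reads $\xi'=\xi_2U+2(\gamma\cdot\xi)e_1$. The vorticity $(\beta,0,-N)$ solves it, so $\mathcal A_N$ is a history. Its rays satisfy
\begin{equation}\label{rays}
k_1'=0,\qquad k_2'=-(N+q/N)k_1-\beta k_3,\qquad k_3'=\beta'k_1/N .
\end{equation}
Its waves satisfy $v'+v_2U+2v_1\gamma\parallel k$. When $k_1=0$ this means
\begin{equation}\label{waves}
v=\Big(v_1,-\frac{k_3w}{N|k|^2},\frac{k_2w}{N|k|^2}\Big),\qquad v_1'=\frac{k_3w}{|k|^2},\qquad w'=(k_3q+k_2\beta')v_1 .
\end{equation}
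In particular $k_*=(0,-\psi,1)$ is a ray. For $\tau\le h/2$ it carries the wave with
\begin{equation}\label{vstar}
v_*=(Y,-Y'/N,0),\qquad\text{and}\qquad k_*\cdot\mathcal A_Nv_*=0 .
\end{equation}
By \eqref{add}, this wave adds no pressure, whatever its amplitude.

\begin{lem}\label{amplifier}
There is a weight $g$, with $g=1$ for $\tau\le h/2$ and $g\le\exp(-ch^{-\delta/2})$ for $\tau\ge h$, which has the following property. Let $A$ be as in Lemma \ref{convex}, with $|A|\le\Gamma$, and let $k$ be a ray. Suppose that on $J$ we have $|A-\mathcal A_N|\le1$, and the lines through $k$ and $k_*$ make an angle at most $1/N$. Then the wave of Lemma \ref{convex} satisfies \eqref{amp}.
\end{lem}
\pf We estimate $|n'|^2=a_{31}^2+a_{23}^2$ on $J$. At the cost of an error $O(1)$ in the $a_{ij}$, we may take $A=U\otimes e_2$ and $k=k_*$. Put $m=(0,1,\psi)/\sqrt{1+\psi^2}$ and write $n=\cos\varphi\,e_1+\sin\varphi\,m$. Then $\pm\hat v=\cos\varphi\,m-\sin\varphi\,e_1$, and
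$$|a_{23}|\ge\tfrac12|\beta\sin\varphi|,\qquad|a_{31}|\ge\tfrac12N\cos^2\varphi-|\beta| .$$
Since $|\beta|\le C\Omega\ll N$, we obtain $|n'|\ge|\beta|/4-C$ for every $\varphi$. Each period of $\psi$ therefore contains an interval of length $c/\Omega$ on which $z''\ge c\Omega^2z$. As $z'\ge0$, the function $z$ grows by a fixed factor $e^{c_0}>1$ in each period. Take $g(t)=\exp(-c_0\Omega\,|J\cap[t,1]|)$, and treat $\tau\le1/\Gamma$ as in Lemma \ref{convex}. This gives \eqref{amp} with the constant $C\Gamma^{1/2}\le\Gamma$. $\square$

\medskip
The next model flow is the sum of one wave and a very small perturbation of the present shear. Let $S=(N_+^2-N^2)^{1/2}$. Orient $\mathcal A_{N_+}$ so that it equals $e_1\otimes(Ne_2+Se_3)$ for $\tau\ge h_+$. Let $H_*$ be its wave which equals $e_1\otimes e_3$ there, and put $B_*=\mathcal A_{N_+}-SH_*$.

\begin{lem}\label{target}
We have $|\partial_t^r(B_*,H_*)|\le C_rN_+^2K^r$ and
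$$|B_*-Ne_1\otimes e_2|+|H_*-e_1\otimes e_3|+|2S\tr(B_*H_*)-q_+|\le K^C/N_+,$$
where $q_+$ belongs to the growth law for $N_+$.
\end{lem}
\pf Use \eqref{rays} and \eqref{waves} with $N_+$ in place of $N$. Here $k_1=0$ and $k_3=\e:=N/N_+$, and initially $k_2=\sqrt{1-\e^2}$, $v_1=1$, $w=0$. The coefficients are $O(K^C)$, and each time derivative costs a factor $K$. The equations give
$$|k_2-1|+|v_1-1|+|w-\beta|\le K^C\e,$$
as well as the derivative bounds. Both $(v_1k_2)'=\e(k_2w/|k|^2-\beta v_1)$ and $(v_1k_3)'$ are then $O(K^C\e^2)$. So in the moving frame $SH_*$ equals its initial value plus $\beta e_3\otimes e_2$, up to $O(K^C/N_+)$. Also $\gamma$, and hence the change of frame, is $O(K^C/N_+)$. This bounds the first two terms. For the third use $2S\tr(B_*H_*)=\tr\mathcal A_{N_+}^2-\tr B_*^2$. $\square$

\subsection{Adding waves to a solution}
For a function on $\R^3\times[0,1]$ and a space $V$ of functions on $\R^3$, let
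$$\|f\|_{\rho,V}=\sum_\alpha\frac{\rho^{|\alpha|}}{\alpha!^2}\sup_t\|\partial^\alpha f(t)\|_V,\qquad\|f\|_\rho=\|f\|_{\rho,H^2}.$$
These Gevrey norms inherit the product estimates of $V$. One derivative costs $C\rho^{-1}(1-\rho'/\rho)^{-2}$ when the radius is reduced from $\rho$ to $\rho'$. We say that $f$ is {\it of class $\Lambda$} if $\|f\|_{1/\Lambda}\le\Lambda$. We use the pressure condition
\begin{equation}\tag{$P_\vartheta$}
|D^2p|\le Q(t)+\vartheta,\qquad D^2p\le\frac1{10\tau^2}+\vartheta .
\end{equation}
Let $\mathbb P$ be the Leray projection.

\begin{lem}\label{bvp}
Let $u$ be an odd solution of (E) on $[0,1]$ with a force $f$. Assume that $u$ and $\nabla p$ are of class $\Lambda$, that $(P_{1/50})$ holds, and that $\|f\|_{1/\Lambda}\le\e\le\Lambda^{-C}$. Let $X(a,t)$ be the flow of $u$, let $F=\nabla X$, and put $\mathcal Lz=F^T(Fz)_{tt}-F_{tt}^TFz$.
\begin{itemize}
\item[(i)] For $\rho\le\Lambda^{-C}$ and $V=H^2$ or $H^3$, the problem $\mathbb P\mathcal Lz=\mathbb P\phi$, $\nabla\cdot z=0$, $z(0)=z(1)=0$ has a unique solution, and $\sum_{j\le2}\|\partial_t^jz\|_{\rho,V}\le\Lambda^C\|\phi\|_{\rho,V}$.
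\item[(ii)] There is an odd unforced solution of class $\Lambda^C$ within $\Lambda^C\e$ of $u$ in $C([0,1];L^2)$.
\end{itemize}
\end{lem}
\pf We have $F_{tt}=(\nabla f-D^2p)(X)F$. Using \eqref{Q} for $\tau\ge\Lambda^{-C}$, and $|\nabla u|\le\Lambda^C$ afterwards, we get $|F^{\pm1}|\le\Lambda^C$. Put $x_j=\sup|\nabla^jX|/j!^2$. The formulas of Duhamel and Fa\`a di Bruno, with the inequality $i!\,j_1!\cdots j_i!\le j!$ for positive integers of sum $j$, give
$$x_j\le\sum_{i\ge2}\Lambda^{Ci}\sum_{j_1+\dots+j_i=j}x_{j_1}\cdots x_{j_i}\qquad(j\ge2).$$
This is the majorant recursion for an analytic implicit function, so $x_j\le\Lambda^{Cj}$. The same argument applies to inverses and compositions. Thus $F^{\pm1},F_t,F_{tt}$ are multipliers of norm $\Lambda^C$ at radius $\Lambda^{-C}$, and composition with $X^{\pm1}$ changes norms and radii only by powers of $\Lambda$.

\step{Proof of (i)} Put $\eta=Fz$. Hardy's inequality $\int|\eta|^2\tau^{-2}dt\le4\int|\eta_t|^2dt$ gives
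$$-\iint z\cdot\mathcal Lz=\iint|\eta_t|^2+\eta\cdot F_{tt}F^{-1}\eta\ge\frac15\iint|\eta_t|^2 .$$
The Lax--Milgram lemma yields a solution in $H^1_0(0,1;L^2)$. The coefficient $\mathbb PF^TF$ of $z_{tt}$ is bounded below by $\Lambda^{-C}$ on divergence free fields. Hence the equation gives $\|z\|_{C^2_tL^2}\le\Lambda^C\|\phi\|_{C_tL^2}$. Apply this to $\partial^\alpha z$, which is justified by difference quotients. Since $\partial^\alpha$ commutes with $\mathbb P$, each commutator term has a derivative on a coefficient. Induction gives the bounds in $H^2$ and $H^3$. In the sum over $\alpha$ the commutators contribute at most $\rho\Lambda^C\sum_{j\le2}\|\partial_t^jz\|_{\rho,V}$, which is absorbed.

\step{Proof of (ii)} We look for $\tilde X=X+\eta$, $\eta=Fw$, with $\det\nabla\tilde X=1$ and $\mathbb P(\nabla\tilde X^T\tilde X_{tt})=0$. By Piola's identity and $\nabla\eta^TX_{tt}=\nabla(\eta\cdot X_{tt})-F_{tt}^T\eta$, these equations read
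$$\nabla\cdot w=-\mathcal Q(w),\qquad\mathbb P\mathcal Lw=-\mathbb P\big(F^Tf\circ X+\nabla\eta^T\eta_{tt}\big).$$
Here $\mathcal Q$ is the quadratic and cubic part of $\det(I+F^{-1}\nabla\eta)$. Use the norm $\sum_{j\le2}\|\partial_t^jw\|_{\rho,H^3}$. No derivative is lost: $\nabla\Delta^{-1}$ maps $L^1\cap H^2$ into $H^3$, and the curl of $\nabla\eta^T\eta_{tt}$ is $\sum_i\nabla\partial_t^2\eta_i\times\nabla\eta_i\in H^2$. Write $w=z-\nabla\Delta^{-1}\mathcal Q(w)$ and solve for $z$ by (i). This defines a contraction on the odd fields of norm at most $\Lambda^C\e$. The map $\tilde X\circ X^{-1}$ is $C^1$ close to the identity, so $\tilde X$ is a diffeomorphism. The required solution is $\tilde X_t\circ\tilde X^{-1}$. $\square$

\begin{pro}\label{packet}
Let $N\le R_0\le\Gamma\le\Lambda\le e^{\sqrt N}$ and $\lambda=\Lambda^{\log N}$. Let $u$ be an odd solution of (E) on $[0,1]$ of class $\Lambda$, with $\nabla u(0,\cdot)$ $\Gamma$-bounded. Let $k_l$ depend linearly on $l\in\mathbb Z^d$. Assume that for $0<|l|\le R_0^2$ it is an amplified ray, with $\Gamma^{-1}\le|k_l|\le\Gamma$. For $0<|l|\le R_0$ let $H_l=v_l\otimes k_l$ be waves with $|H_l|\le\e g$, where
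$$\text{either}\quad d=1,\ \e\le\Gamma,\qquad\text{or}\quad d=3,\ \e\le\Gamma^{-C}.$$
Assume that $D^2p+\chi\sum\Pi[H_l]\cos(l\cdot\varphi)$ obeys $(P_{1/100})$ for all $\chi\in[0,1]$ and $\varphi\in\R^d$.

Then there is an odd solution $u^+$ of class $\lambda^C$ such that at every point, for some such $\chi$ and $\varphi$,
\begin{equation}\label{pk}
\begin{aligned}
&\big|\nabla u^+-\nabla u-\chi\textstyle\sum H_l\cos(l\cdot\varphi)\big|\\
&\quad+\big|D^2p^+-D^2p-\chi\textstyle\sum\Pi[H_l]\cos(l\cdot\varphi)\big|\le\Lambda^{-1}+(d-1)\Gamma^C\e^2 .
\end{aligned}
\end{equation}
At $x=0$ we have $\chi=1$ and $\varphi=0$. Moreover $|u^+-u|\le\Lambda^{-1}$, and for $r\ge1$
\begin{equation}\label{inc}
\|(u^+-u)(t)\|_{H^r}\le C_r\big(\lambda^{-1}\Lambda^{Cr}+\lambda^{Cr}(g(t)+e^{-N/2})\big).
\end{equation}
\end{pro}
\pf Let $X,F$ be as in Lemma \ref{bvp}. The pair $u+(Fw)\circ X^{-1}$, $p+\pi\circ X^{-1}$ solves (E) if
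\begin{equation}\label{weq}
\mathcal Mw+\partial_j(w_jFw)+F^{-T}\nabla\pi=0,\qquad\nabla\cdot w=0,\qquad\mathcal Mw:=Fw_t+2F_tw .
\end{equation}
Put $\xi_l=k_l(0)$. With sums over $|l|\le R_0^2$, we take
$$w=\lambda^{-1}\sum\tilde W_le^{i\lambda\xi_l\cdot a},\qquad\pi=\lambda^{-3/2}\pi_0+\lambda^{-2}\sum_{l\ne0}\pi_le^{i\lambda\xi_l\cdot a},$$
$$\tilde W_0=\lambda^{-1/2}W_0,\qquad\tilde W_l=W_l+i\lambda^{-1}|\xi_l|^{-2}\nabla\times(\xi_l\times W_l)\quad(l\ne0).$$
We require $\nabla\cdot W_0=0$ and $\xi_l\cdot W_l=0$, so that $\nabla\cdot w=0$. For $l\ne0$ the functions $W_l,\pi_l$ are supported in $|a|\le\ell=\Lambda^{-C_1}$, where $C_1$ is large. The modes $|l|\le R_0^2$ of \eqref{weq} are
\begin{gather}
\mathcal M\tilde W_l+F^{-T}(i\xi_l+\lambda^{-1}\nabla)\pi_l+\mathcal N_l=0\quad(l\ne0),\label{osc}\\
\mathcal MW_0+F^{-T}\nabla\pi_0+\lambda^{1/2}\mathcal N_0=0,\label{mean}
\end{gather}
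where $\mathcal N_l=\sum_{l'+l''=l}(i\xi_{l,j}+\lambda^{-1}\partial_j)(\tilde W_{l',j}F\tilde W_{l''})$. Let $Z$ be the collection of unknowns, with norm
$$\|(W_0,\partial_tW_0,\nabla\pi_0)\|_\rho+\sum_{l\ne0}e^{|l|/R_0}\|(W_l,\partial_tW_l,\pi_l)/g\|_{\rho,L^\infty},\qquad c\ell/4\le\rho\le c\ell .$$

The principal part of \eqref{osc} is $\mathcal MW_l+iF^{-T}\xi_l\pi_l$ with $F$ frozen at $a=0$. In terms of $v=F(0,t)W_l$ it is $v'+\nabla u(0,t)v+ik_l\pi_l$. Lemma \ref{green}(i) gives a right inverse of norm $\Gamma^C$ which acts pointwise in $a$. We use the same operator for $l$ and $-l$, so that $w$ stays real and odd. Since $u$ is unforced, $\mathcal Lz=F^T\mathcal Mz_t$. Hence Lemma \ref{bvp}(i) gives a right inverse of norm $\Lambda^C$ for the linear part of \eqref{mean}.

Fix an even Gevrey cutoff $0\le\chi\le1$, supported in the unit ball, with $\chi(0)=1$. Let $Z^0$ have zero mean part, and let its $W_l,\pi_l$ be the Fourier coefficients of
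$$\chi(a/\ell)\sum F(0,t)^{-1}v_l\sin(l\cdot\varphi),\qquad\chi(a/\ell)\sum\frac{2k_l\cdot\nabla u(0,t)v_l}{|k_l|^2}\cos(l\cdot\varphi).$$
It is annihilated by the principal parts, and $\|Z^0\|\le\Gamma^C\e$. Applying the right inverses to the remaining terms leads to an equation $Z=Z^0+\Phi(Z)$, where $\Phi$ is a polynomial of degree two and $\Phi(0)=0$. The terms of $\Phi$ are of three kinds.
\begin{itemize}
\item Freezing the coefficients gives a linear operator of norm at most $\ell\Lambda^C$, with $C$ independent of $C_1$.
\item The products $(\xi_l\cdot W_{l'})FW_{l''}$ with $l',l''\ne0$ vanish if $d=1$. If $d=3$ they give a bilinear operator of norm $\Gamma^C$.
\item Every other term has a factor $\lambda^{-1/2}$ and loses a bounded number of derivatives.
\end{itemize}
On the ball of radius $2\|Z^0\|$, as a map from radius $\rho$ to radius $(1-1/\Lambda)\rho$, the map $\Phi$ therefore has Lipschitz constant at most
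$$\kappa_0=\ell\Lambda^C+(d-1)\Gamma^C\e+\lambda^{-1/4}\le1/4 .$$
After $\lceil\Lambda\rceil$ iterations we obtain $Z$ with $\|Z-Z^0\|\le2\kappa_0\|Z^0\|$ and $\|Z-Z^0-\Phi(Z)\|\le4^{-\Lambda}\|Z^0\|$. The omitted modes $|l|>R_0^2$ of \eqref{weq} carry a factor $e^{-R_0}$.

We have found a solution of class $\lambda^C$ with a force of size $\lambda^Ce^{-N}$. Differentiating the phases shows that it satisfies \eqref{pk} with room to spare, and hence $(P_{1/50})$. The other bounds can be read from the form of $w$. Finally apply Lemma \ref{bvp}(ii). By interpolation the correction is at most $C_r\lambda^{Cr}e^{-N/2}$ in $H^r$. The same holds for the correction to $\nabla p=(I-\mathbb P)(f-u\cdot\nabla u)$. $\square$

\begin{lem}\label{time}
If $u$ is an odd solution of class $\Lambda$ and $|\nabla u|\le\Gamma$, then
$$|\partial_t^r\nabla u(0,t)|\le C_r(\Gamma\log\Lambda)^{r+1}.$$
\end{lem}
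\pf The norm $\|f\|_*=\|f\|_{L^\infty}+\Lambda^{-2}\|f\|_{H^2}$ satisfies $\|f_1f_2\|_*\le C\|f_1\|_*\|f_2\|_*$. By a Littlewood--Paley decomposition, second order Riesz transforms have norm at most $C\log\Lambda$ on it. Start the flow $X$ at a given time, and let $X_r=\partial_t^rX$ at that time. Then $\|\nabla X_1\|_*\le C\Gamma$. Differentiate in time the identity $\det\nabla X=1$ and the Cauchy invariant $\sum_i\nabla\partial_tX^i\times\nabla X^i$. For $r\ge2$ this expresses the divergence and curl of $X_r$ as sums of products of $\nabla X_j$, $j<r$, whose indices add up to $r$. By induction $\|\nabla X_r\|_*\le C_r(\Gamma\log\Lambda)^r$. Now differentiate $\nabla u(X)=\nabla X_t(\nabla X)^{-1}$. $\square$

\subsection{Control of the velocity gradient}
Put $\vartheta_N=10^{-2}-N^{-1/2}$ and $\Lambda_N=\exp\exp\sqrt{\log N}$. Note that $\Lambda_N$ exceeds every fixed power of $N$, while $\log\Lambda_{N_+}=N^{o(1)}$. Our induction hypothesis $\mathbf H(N)$ is the following.
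\begin{itemize}
\item[(a)] $u$ is an odd solution on $[0,1]$ of class $\Lambda_N$ with $|\nabla u|\le4N$. It satisfies $(P_{\vartheta_N})$, and $|D^2p|\le\vartheta_N$ for $\tau\le1/N$.
\item[(b)] $A=\nabla u(0,\cdot)$ is $N^2$-bounded, and $\lambda_2[A]\ge-\vartheta_N$.
\item[(c)] $|A-\mathcal A_N|\le N^{-D}$ for $\tau\le h$, for some orientation of the model flow.
\end{itemize}
We rotate coordinates so that $O(1)=I$, and use the weight $g$ of Lemma \ref{amplifier}.

For $N=N_0$ we use instead $\mathcal A_N\equiv Ne_1\otimes e_2$, with $Y\equiv g\equiv1$, $\psi\equiv0$, and we require (c) on all of $[0,1]$. Such a solution is given by Proposition \ref{packet}, applied to the zero solution with the single wave $Ne_1\otimes e_2$ and $\Lambda=N^{2D}$. In this first stage Lemma \ref{convex} replaces Lemma \ref{amplifier}, and the cutoff $\chi_1$ below is identically one.

Assume $\mathbf H(N)$, and put $t_1=1-1/N$. Let $k$ be the ray of $A$ with $k(t_1)=e_3$. By (b) and (c), $|k-k_*|\le N^{C-D}$ on the interval in (c), so $k$ is amplified. Let $\chi_1$ be a cutoff which increases from $0$ at $\tau=h/2$ to $1$ at $\tau=h/3$. The projection of $\chi_1v_*$ on $k^\perp$ solves the wave equation with an error at most $N^{C-D}g$. By Lemma \ref{green}(i) there is a wave $H^0=v\otimes k$ with $|v-\chi_1v_*|\le N^{C-D}g$. In view of \eqref{vstar},
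\begin{equation}\label{H0}
\begin{gathered}
|H^0|\le2g,\qquad|\tr(AH^0)|\le N_+^{-3}\quad\text{on }[0,1],\\
|A-Ne_1\otimes e_2|+|H^0-e_1\otimes e_3|\le N_+^{-3}\quad\text{on }[t_1,1].
\end{gathered}
\end{equation}
For $0\le s\le S$, the matrix $(A+sH^0)(0)$ is within $N_+^{-1}$ of $A(0)$, or, in the first stage, of a simple shear, whose middle eigenvalue is zero. Thus
\begin{equation}\label{l2}
\lambda_2[A+sH^0]\ge-\vartheta_N-N_+^{-1},
\end{equation}
and Lemma \ref{convex} applies to $A+sH^0$.

Let $K\le s\le K^{1+\delta}$ and $\e_*=N_+^{-0.85}$. Call a history {\it near} if it is within $K^2\e_*$ of $A+sH^0$ on $[0,1]$. By \eqref{add}, near histories are $K^C$-bounded.

\begin{pro}\label{control}
Fix $0<c<\delta$. Let $E$ be the difference of two near histories. Assume that $E=0$ for $\tau\ge2h_+$ and that $|E^{(r)}|\le C_r\e\,(sK^{-c})^r$ for all $r\geq0$. Let $A_1$ be a near history satisfying the hypotheses of Lemma \ref{convex}. Then $A_1$ has rays $k_l$, $l\in\mathbb Z^3$, as in Proposition \ref{packet} with $\Gamma=K^C$, and waves $H_l$ on them, such that
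$$|H_l|\le K^C\e g,\qquad\Big|\sum_{0<|l|\le R_0}H_l-E\Big|\le K^C\e_*\e\quad\text{on }[0,1].$$
\end{pro}
\pf In this proof we replace $A,v,k$ on $[t_1,1]$ by $Ne_1\otimes e_2,e_1,e_3$, and we call the resulting matrix $A+s\,v\otimes k$ by the name $\bar A$. Then $|\bar A-A_1|\le2K^2\e_*$. On $[t_1,1]$ we have $\bar A=\bar s\,\Sigma$, where
$$\Sigma=e_1\otimes\bar e_2,\quad\bar s=\sqrt{s^2+N^2},\quad\bar e_2=\frac{Ne_2+se_3}{\bar s},\quad\bar e_3=\frac{Ne_3-se_2}{\bar s}.$$
Unless stated otherwise, components refer to the basis $(e_1,\bar e_2,\bar e_3)$. The rays of $\bar A$ are
\begin{equation}\label{split}
\tilde k=m+\alpha k,\qquad m'=-A^Tm,\qquad\alpha'=-s\,v\cdot m .
\end{equation}

\step{Step 1: the lattice.} Let $R=\lceil K^{1/100}\rceil$ and $R_0=2R^2$. Let $k_l$ be the ray of $A_1$ with
$$k_l(1)=(l_1,\ l_2,\ l_3+R^{-5}l_1+R^{-10}l_2).$$
For $0<|l|\le R_0^2$ this vector has length at most $R^5$, and its third component has modulus at least $R^{-10}$. So the conserved quantity $|k_l\cdot\omega[A_1]|$ is at least $KR^{-10}/2$. On $J$ we have $|\omega[A_1]|\le3N$, and therefore $|k_l|\ge KR^{-10}/(6N)$. On the other hand, by \eqref{split} and Duhamel's formula, $k_l$ stays within $N^CR^5$ of the line through $k$. On $J$ the angle between these lines is thus at most $N^CR^{15}/K$. By Lemma \ref{amplifier}, $k_l$ is amplified.

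\step{Step 2: a family of waves.} Fix $\kappa_0\in[1,2]$. Consider the rays of $\bar A$ with $\tilde k(1)=(1,\theta,\kappa)$, for $(\theta,\kappa)$ in the complex polydisc
$$\Delta=\{|\theta|\le K^{1/2},\ |\kappa-\kappa_0|\le R^{-1/2}\}.$$
Take $\alpha(1)=\theta$ in \eqref{split}. Then $|m|\le N^C$, and $m$ and $\alpha/s$ vary over $\Delta$ by at most $N^CR^{-1/2}$. At the center of $\Delta$, and for $\tau\le h/2$ (for all $\tau$ in the first stage), \eqref{rays} gives in the frame $O$
$$m_1=1,\qquad m_2=-\kappa_0s/\bar s+N\tau+N^{-1}\textstyle\int_t^1q,$$
up to errors $N^{C-D}$. With errors of the same size,
$$\frac\alpha s=\int_t^1\Big(Y-\frac{Y'm_2}N\Big)=\tau Y+(1-Y)\frac{\kappa_0+o(1)}N .$$
At earlier times $|v|\le N^{C-D}$. Hence $|\alpha|\ge s/(2N)$ on $[0,t_1]$, throughout $\Delta$.

On $\tilde k^\perp$ the matrix $\bar A$ coincides with $A-(s/\alpha)v\otimes m$. On $[0,t_1]$ this is $O(N^C)$, and $\tilde k/\alpha=k+O(N^C/K)$. Represent a vector of $\tilde k^\perp$ by its projection $w$ on $k^\perp$. On $[0,t_1]$ the wave equation becomes a linear system for $w$. Its coefficients are holomorphic in $\Delta$ and vary there by at most $N^CR^{-1/2}$.

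At the center of $\Delta$ take the wave $\tilde H_0$ of Lemma \ref{convex}, with $|\tilde H_0(t_1)|=1$, and let $w_0$ represent it. Then $|\tilde H_0(t')|\le N^{1/2}|\tilde H_0(t)|$ for $t'\le t\le t_1$, and $|\tilde H_0|\le K^Cg$ by Lemma \ref{amplifier}. In \eqref{tri} only the restriction of $\bar A$ to $\tilde k^\perp$ occurs, and $|\tilde k|$ varies on $[0,t_1]$ by a factor at most $N^C$. So the propagator from $t'$ to $t$ is bounded by $N^C|w_0(t)|/|w_0(t')|$. By Duhamel's formula, the solutions with $w(0)=w_0(0)$ satisfy $|w-w_0|\le N^CR^{-1/2}|w_0|$ in $\Delta$. They define a holomorphic family of waves $\tilde H$ with $|\tilde H-\tilde H_0|=o(1)|\tilde H_0|$ on $[0,t_1]$.

On $[t_1,1]$ use the time variable $x=\bar s(t-1)$, and put $y=\theta-x$, $\varrho=\sqrt{1+\kappa^2}$. Then $\tilde k=(1,y,\kappa)$, and for real parameters $\tilde H=c_1G_\kappa(y)+c_2Z_\kappa(y)$, where
$$Z_\kappa=(\kappa,0,-1)\otimes\tilde k,\qquad G_\kappa=(-yV_2-\kappa V_3,\,V_2,\,V_3)\otimes\tilde k,$$
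$$V_2=\frac1{y^2+\varrho^2},\qquad V_3=\int_y^\infty\frac{2\kappa\,dy'}{(y'^2+\varrho^2)^2}.$$
With $\zeta=\omega[\tilde H]$ one computes $c_1=\zeta_3-\kappa\zeta_1$. At the center of $\Delta$ and at $t=t_1$ we have $|\zeta|=1$, $y=\bar s/N$ and $\zeta_2=-(\zeta_1+\kappa\zeta_3)/y=o(1)$. The inequality $a_{33}\ge-1/(2\tau)$ of Lemma \ref{convex} gives
$$-\frac N2-o(1)\le\bar s\zeta_1\zeta_2=-N(1-\zeta_2^2-c_1\zeta_3).$$
Thus $|c_1|\ge1/4$ in $\Delta$, and we divide the family by $c_1$. We obtain waves $\tilde H_{\theta,\kappa}$ of $\bar A$ which on $[0,t_1]$ are holomorphic in $\Delta$ and bounded by $K^Cg$, and
\begin{equation}\label{fam}
\tilde H_{\theta,\kappa}=G_\kappa(\theta-x)+c_2(\theta,\kappa)Z_\kappa(\theta-x)\quad\text{on }[t_1,1].
\end{equation}
The coefficient $c_2$ is holomorphic and $O(K^C)$ in $\Delta$, since it is determined at $t_1$, where ${\rm Re}\,y\gg K^{1/2}$.

\step{Step 3: the waves $G_\kappa$ span.} Call a trace free matrix $E(x)$ a {\it linearized history} if $\dot P[E]=-\partial_xE-\Sigma E-E\Sigma$ is symmetric. The wave $G_\kappa(\theta-x)$ is one, with $\dot P=-2\tilde k\otimes\tilde k/|\tilde k|^4$. Let $\hat G_\kappa(\nu)=\int e^{i\nu y}G_\kappa(y)dy$. This distribution is a continuous function for $\nu\ne0$, because $G_\kappa'''\in L^1$.

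Let $e^{i\nu x}E_0$ be a linearized history, with $\nu\neq0$ and $\dot P=e^{i\nu x}P$. The map $E_0\mapsto P$ is injective, since $\Sigma$ is nilpotent, and $2P_{12}=i\nu\tr P$. So $E_0$ is determined by the five numbers
$$\tr P,\qquad\frac{2P_{11}+2P_{33}-\tr P}{|\nu|},\qquad2P_{11},\qquad\frac{2P_{23}}{i\nu},\qquad2P_{13}.$$
For $E_0=\hat G_\kappa(\nu)$ these equal $-2\pi\varrho^{-1}e^{-\varrho|\nu|}$ times
$$1,\qquad\varrho,\qquad\varrho^{-2}+|\nu|\varrho^{-1},\qquad\kappa,\qquad\kappa(\varrho^{-2}+|\nu|\varrho^{-1}).$$
For each $|\nu|\in[0,1]$ these five functions of $\kappa\in\R$ are linearly independent, as one sees by separating even and odd parts. Being analytic, they are independent on $[1,2]$. By compactness there are finitely many $\kappa_j\in[1,2]$ at which they give a matrix of rank five for all $|\nu|\in[0,1]$. Consequently
\begin{equation}\label{span}
E_0=|\nu|^{-1}\sum_j\big(M_j(\nu)E_0\big)\,\hat G_{\kappa_j}(\nu),\qquad0<|\nu|\le1,
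\end{equation}
with linear functionals $M_j(\nu)$ that are smooth on $[-1,0]$ and on $[0,1]$.

\step{Step 4: synthesis.} Symmetry of $\dot P[E]$ is equivalent to $E\bar e_3=\Sigma\,\omega[E]-\partial_x\omega[E]$. Hence the linearized histories are exactly the matrices $\mathcal D\phi$, where $\phi=(\omega[E],E_{11},E_{21})$ is an arbitrary function and $\mathcal D$ is a first order operator with constant coefficients. For the given $E$, subtracting the vorticity equations of the two near histories gives $E=\mathcal D\phi+O(K^C\e_*\e)$.

Let $L=2\bar sh_+$, so that $2K^\delta\le L\le R^{1/2}$. Fix a large even integer $r$. Extend $\phi$ to $x>0$ by its Taylor polynomial, cut off on the scale $K^c$, and add $r$ bumps of size $O(\e)$ on $[L/2,L]$. We can arrange that $\phi$ is supported in $[-L,L]$, has $r$ vanishing moments, and satisfies $|\phi^{(i)}|\le C\e K^{-ci}$ for $i\le r$. A smooth cutoff to frequencies $|\nu|\le1$ changes $\mathcal D\phi$ by at most $C\e LK^{-cr}$. Apply \eqref{span} to the Fourier transform of the result, and take real parts. For $r$ large we get
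$$E(x)=\sum_j\int\mu_j(\theta)G_{\kappa_j}(\theta-x)\,d\theta+O(K^C\e_*\e),\qquad x\le0.$$
Here $\hat\mu_j\in C^{r-2}$ is supported in $[-1,1]$ and vanishes to order $r-1$ at $0$, and $|\hat\mu_j^{(i)}|\le C\e L^{i+2}$. In particular $\mu_j$ is the third derivative of an integrable function, so $\nu=0$ contributes nothing. Also
$$|\mu_j(\theta)|\le C\e L^2(1+|\theta|/L)^{2-r},\qquad\int\theta^i\mu_j\,d\theta=0\quad(i\le r/2).$$
Restricting the integrals to $|\theta|\le R$ costs at most $CK^C\e(L/R)^{r-2}$. If $\Psi$ is holomorphic and bounded by one in $|\theta|\le K^{1/2}$, Taylor's formula gives
$$\Big|\int_{-R}^R\mu_j\Psi\,d\theta\Big|\le CK^C\e\big((L/R)^{r-2}+(RK^{-1/2})^{r/2}\big).$$
Apply this to $\tilde H_{\theta,\kappa_j}(t)$ for $t\le t_1$, where $E=0$, and to the last term of \eqref{fam} for $t\ge t_1$. For $r$ large we conclude that
$$\Big|E-\sum_j\int_{-R}^R\mu_j(\theta)\tilde H_{\theta,\kappa_j}\,d\theta\Big|\le K^C\e_*\e\quad\text{on }[0,1].$$

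The vectors $k_l(1)/R$ with $l_1=R$ have the form $(1,\theta,\kappa)$, where $(\theta,\kappa)$ runs through an almost square lattice of mesh $1/R$. The derivatives of $\tilde H_{\theta,\kappa}$ of order $r$ in $(\theta,\kappa)$ are at most $C_rK^CR^{r/2}$. By local Lagrange interpolation we replace each $\tilde H_{\theta,\kappa_j}$ by a bounded combination of neighboring lattice waves, with error $C_rK^CR^{-r/2}$. Only indices $|l|\le R_0$ occur. Finally, Lemma \ref{green}(ii) and Step 1 replace these waves of $\bar A$ by waves of $A_1$, with total error $K^C\e_*\e$. $\square$

\subsection{The induction}
\begin{pro}\label{ind}
If $u$ satisfies $\mathbf H(N)$, there is a solution $u_+$ satisfying $\mathbf H(N_+)$ with $|u_+-u|\le1/N$. If $N>N_0$, its vorticity at the origin has modulus at least $N/3$ for $h_+\le\tau\le h$. For each $r$ and all sufficiently large $N>N_0$, we have $\|(u_+-u)(t)\|_{H^r}\le1/N$ for $\tau\ge h$.
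\end{pro}
\pf We add the wave $SH^0$ in $2D+1$ portions. After each portion except the last, we use Proposition \ref{control} to move the underlying history toward $B_*$. Since the shear increases each time, the errors left by one correction vary slowly relative to the next. Put $c=\delta/(4D)$, $s_0=0$, $s_i=K^{1+2ci}$ for $1\le i\le2D$, and
$$\e_i=N_+^{-0.9-0.8i},\qquad I_i=\Big\{\tau\le\Big(2-\frac i{2D}\Big)h_+\Big\}.$$
By a {\it pair} we mean a history together with one of its waves. We construct solutions $u^i$ with $\nabla u^i(0,\cdot)=B^i+s_iH^i$, where $(B^i,H^i)$ is a pair whose ray has initial value $k(0)$, and:
\begin{itemize}
\item[(1)] on $I_i$, the pair $(B^i,H^i)$ is within $\e_i$ of a fixed rotation of $(B_*,H_*)$;
\item[(2)] $|B^{i+1}-B^i|+|H^{i+1}-H^i|/g$ is at most $K^C\e_i$ on $[0,1]$, and at most $K^C\e_1$ for $\tau\ge h_+$.
\end{itemize}
We start with $u^0=u$ and $B^0=A$. Then (1) holds by \eqref{H0} and Lemma \ref{target}.

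The following bounds are maintained along the way. By (2), all pairs stay within $\e_*$ of $(A,H^0)$, and $|H^i|\le3g$. So the histories used in Step 2 are near, and the ray of $H^i$ is amplified. By \eqref{add} and \eqref{H0}, every wave added before the last portion has $|\Pi|\le K^C\e_*$. Together with \eqref{l2}, this preserves the hypotheses of Lemma \ref{convex} and the pressure hypothesis of Proposition \ref{packet}. Also $|\nabla u^i|\le4N+3s_i+1$. We apply Proposition \ref{packet} $4D+1$ times, and each time $\log\Lambda$ is multiplied by $C\log N$. Hence $\Lambda$ stays between $\Lambda_N$ and $\Lambda_{N_+}$.

\step{Step 1: joining the pair to the target.} Let $(B,H)$ be a pair, and let $\omega_1,\omega_2,\omega_3$ be the components of $\omega[B]$ in the frame $(\hat v,\hat k,n)$. By \eqref{frame} the vorticity equation reads
\begin{gather*}
\omega_1'=a_{11}\omega_1+2a_{21}\omega_2,\qquad\omega_2'=a_{22}\omega_2,\\
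\omega_3'=(a_{13}+a_{31})\omega_1+2a_{23}\omega_2+a_{33}\omega_3 .
\end{gather*}
On $I_i$ our pairs have $\omega_2\approx-N$ and $|H|\approx1$. In this range the five functions
$$y=(\omega_1,\omega_2,\omega_3,|H|,a_{31})$$
can be prescribed freely, and they determine the pair up to a fixed rotation. Indeed, they give $a_{22}$, $a_{33}=(\log|H|)'$, $a_{11}=-a_{22}-a_{33}$ and $a_{13}=a_{31}+\omega_2$. The equations above then give $a_{21}$ and $a_{23}$, and $a_{12}=a_{21}-\omega_3$, $a_{32}=a_{23}+\omega_1$. The frame is found from \eqref{frame}.

Let $y^i$ and $y_*$ belong to $(B^i,H^i)$ and $(B_*,H_*)$. Let $\chi$ be a cutoff, varying on the scale $h_+/D$, which vanishes outside $I_i$ and equals one on $I_{i+1}$. Let $(B^\sharp,H^\sharp)$ be the pair which equals $(B^i,H^i)$ outside $I_i$ and corresponds to $y^i+\chi(y_*-y^i)$ on $I_i$. On $I_{i+1}$ it is exactly a rotation of $(B_*,H_*)$.

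Put $s=s_{i+1}$ and $\Omega_i=sK^{-c}=\max(K,s_i)K^c$. Lemma \ref{time}, the wave equation and Lemma \ref{target} give
$$|\partial_t^r(B^i,H^i)|+|\partial_t^r(B_*,H_*)|\le C_rN_+^2(\Omega_iK^{-c/2})^r .$$
For large $r$ this is at most $C_r\e_i\Omega_i^r$. Since $|I_i|\ge1/\Omega_i$, interpolation on $I_i$ shows that the difference in (1) has $r$-th derivative at most $C_r\e_i\Omega_i^r$ for every $r$. In the same way $|\partial_t^r(B^i,H^i)|\le C_r\e_*\Omega_i^r$ on $I_i$ for $r\ge1$. The formulas above now yield
\begin{equation}\label{steer}
|\partial_t^r(B^\sharp-B^i,H^\sharp-H^i)|\le C_rK^C\e_i\Omega_i^r .
\end{equation}
For $i=0$ and $\tau\ge h_+$ the target is constant. On that interval \eqref{H0} allows us to replace $\e_0$ by $N_+^{-3}$ in \eqref{steer}.

\step{Step 2: realizing the new pair.} Apply Proposition \ref{packet} with $d=1$ and the single wave $(s-s_i)H^i$. The new history $A_1$ is within $\Lambda_N^{-1}$ of $B^i+sH^i$. By \eqref{steer}, Proposition \ref{control} applies to $A_1$ and
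$$E=(B^\sharp+sH^\sharp)-(B^i+sH^i),\qquad\e=K^C\e_i .$$
Add the resulting waves by Proposition \ref{packet} with $d=3$. We obtain a solution $u^{i+1}$ with
$$|\nabla u^{i+1}(0,\cdot)-B^\sharp-sH^\sharp|\le K^C(\e_*\e_i+\e_i^2)+2\Lambda_N^{-1}\le K^C\e_*\e_i .$$
By Lemma \ref{green}(ii) its history has a wave $H^{i+1}$ with $|H^{i+1}-H^\sharp|\le K^C\e_*\e_ig$. Set $B^{i+1}=\nabla u^{i+1}(0,\cdot)-sH^{i+1}$. Since $K^C\e_*\e_i\le\e_{i+1}$, both (1) and (2) follow.

\step{Step 3: the last portion.} Let $(B,H)=(B^{2D},H^{2D})$, $S'=S-s_{2D}$ and $n_0=\lceil K^3\rceil$. By the properties of the Fej\'er kernel,
$$f(\varphi)=\sum_{l=1}^{n_0-1}f_l\cos l\varphi,\qquad f_l=\frac{2(1-l/n_0)}{n_0-1},$$
satisfies $f(0)=1$ and $-1/(n_0-1)\le f\le1$. We define $u_+$ by Proposition \ref{packet} with $d=1$, $H_l=S'f_lH$ and $\Gamma=N_+^2$. To justify this, we estimate the pressure increment $\chi f(\varphi)S'\Pi[H]$.

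For $\tau\ge h_+$, (2) and \eqref{H0} bound it by $N_+K^C\e_1\le N_+^{-1/2}$. For $\tau\le h_+$, (1) and Lemma \ref{target} show that it equals
$$-\chi f(\varphi)\,q_+\,\hat k\otimes\hat k+O(N_+^{-1/2}).$$
The main term has norm at most $|q_+|$. It is bounded above by $1/(10\tau^2)$ where $f\ge0$, and by $C/K$ where $f<0$. On this interval the pressure of $u$ satisfies $|D^2p|\le\vartheta_N$. All errors add up to less than $1/N<\vartheta_{N_+}-\vartheta_N$. So the proposition applies, and (a) holds for $N_+$.

We have $|\nabla u_+(0,\cdot)-B-SH|\le\Lambda_N^{-1}$. Thus (c) follows from (1), since $2N_+\e_{2D}\ll N_+^{-D}$. For $\tau\ge h_+$ the new history is within $N_+^{-1/2}$ of $A+SH^0$. Hence (b) follows from \eqref{add} and \eqref{l2}. Moreover $k\cdot\omega[A+SH^0]=k\cdot\omega[A]=-N+o(1)$, and $|k|\le2$ for $\tau\le h$. This gives the lower bound for the vorticity. The bounds for $u_+-u$ follow from Proposition \ref{packet}. In \eqref{inc} we use $\lambda=\Lambda^{\log N}$, $\log\lambda=N^{o(1)}$, and the bound for $g$ in Lemma \ref{amplifier}. $\square$

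\subsection{Conclusion}
Let $u_j$ be the solution satisfying $\mathbf H(N_j)$. By Proposition \ref{ind}, the $u_j$ are uniformly bounded and converge in $C([0,t];H^r)$ for every $t<1$ and every $r$. The limit $u$ solves (E) on $[0,1)$, with $u_0\in H^\infty$, and
\begin{equation}\label{final}
\|D^2p(t)\|_{L^\infty}\le Q(t)+1 .
\end{equation}
For large $j$ we have $|\omega(0,t)|\ge N_j/4$ when $h_{j+1}\le\tau\le h_j$. This proves assertion (i) in both theorems. Since $h_jN_j\to\infty$, it also proves the claim in Remark 1.1. It remains to choose the growth laws. We write $Y=\exp(-\int_t^1\sigma)$ with $\sigma\ge0$, so that $q=\sigma'+\sigma^2$.

\medskip
\noindent{\bf Proof of Theorem \ref{t1}: } Fix $\phi\in C_c^\infty((0,\delta))$ with $0\le\phi\le1$, $\phi\not\equiv0$, and define $a_0$ by $a_0\int\phi=2bD$. Take
$$\sigma=\frac{a_0}\tau\,\phi\Big(\frac{\log(h/\tau)}{\log(1/h)}\Big).$$
Then $\int\sigma=2bD\log(1/h)\ge D\log N$, and
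$$\tau^2q=a_0\phi+a_0^2\phi^2+\frac{a_0\phi'}{\log(1/h)}.$$
On the support of $\sigma$ we have $1/\tau\le N^{1/b}$, so \eqref{law} holds. The $q_j$ have disjoint supports. Hence $Q\le(a_0^2+a_0+1)\tau^{-2}$, which gives \eqref{Q}. Now \eqref{final} proves (ii) with $M=a_0^2+a_0+2$. $\square$

\medskip
\noindent{\bf Proof of Theorem \ref{t2}: } Let $\Theta=h^{-\delta/10}$ and $n_1=20bD/\delta$. Take $n_1$ equally spaced times $t^i$ in $\{h/6\le\tau\le h/4\}$, and a bump function $\phi\ge0$ with integral one. Let $\tilde Y$ equal one for $\tau\ge h/3$ and solve
$$\tilde Y''=\Theta^4h^{-2}\sum_i\phi\big(\Theta^3(t-t^i)/h\big)\,\tilde Y .$$
After each pulse, $\tilde Y'$ is at least $\Theta/h$ times the value of $\tilde Y$ before the pulse. Hence $\tilde Y\ge(c\Theta/n_1)^{n_1}\ge N^D$ at $\tau=h/12$. From then on $\tilde Y$ is affine and $\tilde Y'/\tilde Y\le C/h$. Put $\sigma=\chi(\Theta\tau/h)\tilde Y'/\tilde Y$, where $\chi$ is a cutoff with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$.

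Then $q$ consists of the pulses and of a term of size $C\Theta h^{-2}$, supported in $h/\Theta\le\tau\le2h/\Theta$. There $\tau^2|q|\le C/\Theta$, so \eqref{law} holds. In \eqref{Q}, each pulse multiplies $y+\tau y'$ by at most $C\Theta$, and $\tau^2Q\le1$ away from the pulses. Since $\prod_{h_j\ge\tau}(C\Theta_j)^{n_1}\le\tau^{-C}$, condition \eqref{Q} holds. Finally
$$\int_0^1|q|^{\theta_0}dt\le Ch^{1-2\theta_0}\big(\Theta^{4\theta_0-3}+\Theta^{\theta_0-1}\big)\le Ch^{\delta/50}.$$
This is summable over $j$, and \eqref{final} completes the proof. $\square$

\end{document}
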